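\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cN{\mathcal N}
\def\cG{\mathcal G}
\def\su{\mathsf u}
\def\sw{\mathsf w}
\def\HD{\dim_{\mathrm H}}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\title[Newhouse phenomena have full Hausdorff dimension]{Newhouse phenomena have full Hausdorff dimension in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for an open and dense set of sufficiently smooth one-parameter families of surface diffeomorphisms unfolding a dissipative homoclinic tangency, the parameters with infinitely many sinks form a set of Hausdorff dimension $1$. The previous lower bound, due to Berger and De Simoi, was $1/2$.
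\end{abstract}
\maketitle

\section*{Introduction}
Palis conjectured~\cite{Pa00} that almost every member of a generic family of diffeomorphisms has only finitely many attractors. On surfaces, this conjecture is put to the test by homoclinic tangencies. Newhouse~\cite{Ne74,Ne79} showed that a tangency of an area contracting saddle is accumulated by open sets in which a generic diffeomorphism has infinitely many sinks. Robinson~\cite{Ro83} found the same behavior along nondegenerate one-parameter unfoldings: the set $\cN$ of parameters with infinitely many sinks is residual in some intervals.

The metric size of $\cN$ is much less understood. Upper bounds are known for restricted classes of sinks. For sinks that pass once near the tangency of a linear horseshoe, Tedeschini-Lalli and Yorke~\cite{TLY} obtained a parameter set of measure zero, and Wang~\cite{Wa90} proved that this set has positive dimension. Gorodetski and Kaloshin~\cite{GK07} extended the measure zero statement to prevalent maps and to sinks that pass few times near the tangency. Concerning the whole set $\cN$, Berger and De Simoi~\cite{BDS} proved that $\HD\cN\ge 1/2$ for generic smooth unfoldings, and asked whether this bound is optimal.

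Since then, Berger~\cite{Be16,Be17} and Berger--Biebler~\cite{BB26} have constructed locally generic families with infinitely many sinks at all, or almost all, parameters. These families consist of non-invertible maps or act in dimension at least three. For surface diffeomorphisms, Benedicks, Martens and Palmisano~\cite{BMP} found laminations of codimension two along which infinitely many sinks persist. Mints and Turaev~\cite{MT26} proved that $\cN$ has interior points for a dense set of families meeting the dissipative Newhouse domain; their result does not apply to generic families.

Here we prove that $\HD\cN=1$ for an open and dense set of sufficiently smooth one-parameter unfoldings. The exponent $1/2$ comes from the geometry of a single fold: a sink made from an orbit segment with expansion $D$ survives on a parameter interval of length $D^{-2}$, and such intervals are about $D^{-1}$ apart. We work instead with a \emph{chain} of $N$ folds, each sent close to the critical point of the next one. A chain contracts so strongly that its whole image follows one orbit for a long time, and the parameter can be used to prescribe the itinerary of this orbit in a horseshoe.

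The proof has two ingredients. First, by prescribing only a negligible part of the itinerary, we can place the critical values of many folds wherever we like, all at the same time (Proposition~\ref{p_folds}). Second, $O(k)$ such adjustable folds suffice to build a new chain of $k^2$ folds (Lemma~\ref{l_chain}). Chains therefore reproduce themselves with no further perturbation of the family, and each generation leaves a sink behind. The rest of the itinerary is free, and this gives the dimension.

Orbits that link successive folds were used to construct wandering domains by Colli--Vargas~\cite{CV01}, Kiriki--Soma~\cite{KS17} and Berger--Biebler~\cite{BB23}. Composing folds to produce prescribed jets, and perturbing a flat tangency to produce a prescribed return map, are ideas of Gonchenko, Turaev and Shilnikov~\cite{GTS01,GTS07}. As in~\cite{BDS}, the dimension is carried by a Cantor set whose scales decrease very fast.

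Section~\ref{s_statement} states the Main Theorem and reduces it to two facts about chains. Section~\ref{s_proof} shows that one long chain implies full dimension, and Section~\ref{s_concl} lists what remains open. The first chain is constructed in Appendix~\ref{s_seed}.

\section{Statement of the Main Theorem}\label{s_statement}
\subsection{Main definitions}
Let $M$ be a surface. By a \emph{$C^r$-family} we mean a family $(f_a)_{a\in\R}$ of diffeomorphisms of $M$ which is jointly $C^r$ in the parameter and the point. We use the topology of $C^r$-convergence on compact sets, and we put
\[
\cN:=\{a\in\R:\ f_a\text{ has infinitely many sinks}\}.
\]
Given $\theta>1$, a periodic saddle with multipliers $|\lambda|<1<|\sigma|$ is \emph{$\theta$-dissipative} if $|\sigma|^{-\theta}<|\lambda|<|\sigma|^{-1}$. Every area contracting saddle is $\theta$-dissipative for some $\theta$. A homoclinic tangency is \emph{unfolded nondegenerately} if it is quadratic and the two tangent arcs move across each other with nonzero speed. For an open interval $\mathcal J$, let $\mathcal U^r_\theta(\mathcal J)$ be the open set of $C^r$-families that nondegenerately unfold a homoclinic tangency of a $\theta$-dissipative saddle at some parameter in $\mathcal J$.

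The remaining definitions serve the proof. We fix $\theta$ and set
\[
\ell:=\lceil 15\theta\rceil+16,\qquad U:=(-4,4)^2,\qquad R:=[-1,1]^2 .
\]
Suppose that, for $a$ in a compact interval $J$, we are given a chart with range $U$, jointly $C^\ell$ in $a$ and the point. An \emph{iterate} is a map $T=f_a^m$ read in this chart, with $m\ge1$ independent of $a$. Its components are written $T^x,T^y$. The symbols $d$ and $D$ denote differentials in the phase variables only.

A \emph{box} is a rectangle $\{(z+\rho u,\rho'v):|u|,|v|\le1\}\subset U$, where $\rho\ne0$ and $\rho'>0$, together with its coordinates $(u,v)$. For instance, $R$ is a box. A nonzero vector is \emph{horizontal} if $|\dot v|\le|\dot u|$.

\begin{defi}
A \emph{branch} from a box $B$ to a box $B'$ is an iterate $T$, restricted to a rectangle $[u_-,u_+]\times[-1,1]$ of $B$ and with values in $U$, such that for all $a\in J$, in the coordinates of $B$ and $B'$:
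\begin{itemize}
\item $|T^y|<1$ everywhere, $T^x<-1$ on one vertical side and $T^x>1$ on the other;
\item $DT$ sends each horizontal vector $(\dot u,\dot v)$ to a vector $(\dot u',\dot v')$ with $|\dot u'|>3|\dot u|$ and $|\dot v'|<|\dot u'|/2$.
\end{itemize}
\end{defi}

\begin{defi}
The family is \emph{prepared} over $J$ if:
\begin{itemize}
\item some iterate equals $T_0(x,y)=(\sigma x,\lambda y)$ at the points of $U$ where $|\sigma x|<4$, with $\sigma=\sigma(a)>3$ and $\sigma^{-\theta}<\lambda=\lambda(a)<\sigma^{-1}$, and $T_0$ restricts to a branch from $R$ to $R$;
\item there is a branch $T_1$ from $R$ to $R$ on whose domain $\partial_xT_1^x<0$ and none of $x$, $T_1^y$, $\partial_x^2T_1^x$ vanishes.
\end{itemize}
\end{defi}

\begin{defi}\label{d_chain}
Let $s>1$ and $N:=\lceil s^{100}\rceil$. Let $I\subset J$ be a segment of length at most $N^{-4}$, with an affine coordinate $\alpha\in[-1,1]$. A \emph{chain of size $s$ over $I$} consists of boxes $B_0,\dots,B_N$ and iterates $F_g\colon B_g\to U$. The boxes lie in $\{1/s\le|x|\le1\}$ and satisfy $e^{-s}\le|\rho|,\rho'\le N^{-2}$. Read in the coordinates of $B_g$ and $B_{g-1}$, with $B_{-1}:=R$, and regarded as functions of $(\alpha,u,v)$, the iterates satisfy:
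\begin{enumerate}[(C1)]
\item there are constants $e^{-s}\le|K_g|\le N^{-2}$ and maps $E_g$ with $\|E_g\|_{C^2}\le N^{-2}$ such that
\[
F_0=(2\alpha+u-\tfrac12,0)+E_0,\qquad F_g=(\tfrac12,0)+K_g\big((u^2,0)+E_g\big)\quad(g\ge1);
\]
\item $\|F_g\|_{C^\ell}\le e^s$ for $g\ge0$;
\item $|dF_g^x|\ge\max(e^{-s},|dF_g^y|)$ at every point, for $g\ge1$.
\end{enumerate}
\end{defi}

\subsection{Main results}
\begin{mthm}
For every $\theta>1$ there is an integer $r_0(\theta)$ with the following property. Let $r_0(\theta)\le r\le\infty$ and let $\mathcal J$ be an open interval. Then every family in an open and dense subset of $\mathcal U^r_\theta(\mathcal J)$ satisfies
\[
\HD(\cN\cap\mathcal J)=1 .
\]
\end{mthm}

The exceptional families form a nowhere dense set. Taking the union of these sets over integers $\theta$ and intervals with rational endpoints, we get:

\begin{coro}
For a residual set of $C^\infty$-families, $\cN$ has Hausdorff dimension $1$ in every neighborhood of every parameter at which a homoclinic tangency of an area contracting saddle is nondegenerately unfolded.
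\end{coro}

\begin{rema}
For $r=\infty$ there is no condition on the saddle besides $|\lambda\sigma|<1$. In finite regularity our threshold grows with $\theta$, whereas the bound $1/2$ is stated in~\cite{BDS} for all $r\ge24$.
\end{rema}

The Main Theorem is the conjunction of the next two statements.

\begin{prop}\label{p_main}
For every prepared family there is $s_0$ such that, if the family has a chain of size $s\ge s_0$ over $I$, then $\HD(\cN\cap I)=1$. The same $s_0$ works for all prepared families whose iterates $T_0,T_1$ are $C^\ell$-close to the given ones near their domains.
\end{prop}

\begin{theo}\label{t_seed}
Let $r_0(\theta)\le r\le\infty$. Every family in an open and dense subset of $\mathcal U^r_\theta(\mathcal J)$ is prepared over some $J\subset\mathcal J$ and has a chain to which Proposition~\ref{p_main} applies.
\end{theo}

\section{Proof of Proposition~\ref{p_main}}\label{s_proof}
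Starting from a chain of size $s$, we shall find many subintervals of $I$, each carrying a sink and a chain of size $s^{3/2}$. They are indexed by itineraries in a horseshoe.

\begin{defi}
A \emph{horseshoe of type $(q,\Lambda)$} consists of a box $B_*$, a branch from $R$ to $B_*$ (the \emph{entrance}), a branch from $B_*$ to $R$ (the \emph{exit}), and $q$ branches from $B_*$ to $B_*$ (the \emph{loops}). The loops have disjoint domains and satisfy $|\dot u'|<(\Lambda-1)|\dot u|$ on horizontal vectors.
\end{defi}

There is always a \emph{trivial} horseshoe, with $B_*=R$, $q=1$ and all three branches equal to $T_0$.

We fix a prepared family, a horseshoe of type $(q,\Lambda)$ and a chain of large size $s$ over $I$. We put
\[
s':=s^{3/2},\qquad P:=s^{1.1},\qquad n:=s^{1.4},\qquad L:=s^4,\qquad\delta:=e^{-s^3}.
\]
Powers of $s$ are rounded up when used as integers. The symbols $O$, $o$ and $\asymp$ refer to $s\to\infty$. They depend on $\theta$ and on the branches, in a way that is uniform under small $C^\ell$-perturbations, but not on the chain. For a number $X$, the notation $X=e^{O(s)}$ means $\big|\log|X|\big|=O(s)$, and similarly with other exponents.

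\subsection{Steering the image of a chain}
For $1\le g\le N$ define
\[
G_g:=F_0\circ\dots\circ F_g,\qquad\epsilon_g:=K_1\cdots K_g,\qquad p(\alpha):=G_N(\alpha,\tfrac12,0),\qquad\hat G_g:=\frac{G_g-p}{\epsilon_g}.
\]

\begin{lemm}\label{l_G}
\begin{enumerate}[(i)]
\item $p(\alpha)=(2\alpha,0)+O(N^{-2})$ in $C^1$.
\item For each fixed $\alpha$, $\hat G_g=(u^2-\frac14,0)+O(1/N)$ in $C^2$.
\item The norms $\|G_g\|_{C^\ell}$, $\|\hat G_g\|_{C^{\ell-1}}$ and $\|D\hat G_g\|_{C^{\ell-1}}$ in $(\alpha,u,v)$ are at most $e^{O(s)}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $Z_h:=F_{h+1}\circ\dots\circ F_g$, with $Z_g$ the identity. By (C1), $Z_h=(\frac12,0)+O(N^{-2})$ in $C^1$ for $h<g$, which gives (i). Since $\|DF_h\|=o(1)$ for $h\ge1$, the chain rule and (C2) give
\[
\|Z_{h-1}\|_{C^m}\le\tfrac12\|Z_h\|_{C^m}+O(e^s)(1+\|Z_h\|_{C^{m-1}})^m\qquad(2\le m\le\ell).
\]
By induction on $m$, all the $Z_h$, and hence $G_g$, have $C^\ell$-norm at most $e^{O(s)}$. Now
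\[
D\hat G_g=(DF_0\circ Z_0)\prod_{h=1}^g\big(K_h^{-1}DF_h\circ Z_h\big).
\]
In $C^1$, the last factor is $\diag(2u,0)+O(N^{-2})$ and all the others are $\diag(1,0)+O(N^{-2})$. So the product is $\diag(2u,0)+O(1/N)$ in $C^1$. Each of its derivatives of order less than $\ell$ is a sum of at most $(N+1)^\ell$ terms bounded by $e^{O(s)}$. Finally, $\hat G_g$ vanishes at the point $F_{g+1}\circ\dots\circ F_N(\frac12,0)=(\frac12,0)+O(N^{-2})$. Integrating $D\hat G_g$ from this point completes (ii) and (iii).
\end{proof}

A \emph{word} $W$ is a finite sequence of branches, each starting at the box where the previous one ends. We write $0,1$ for the letters $T_0,T_1$, and $T_W$ for the composition, in which the first letter acts first. If $W$ starts at $R$, let
\[
p_W(\alpha):=T_W(p(\alpha)),\qquad A_W(\alpha):=DT_W(p(\alpha)),
\]
and let $I_W$ be the set of $\alpha$ for which $p_W(\alpha)$ is defined and lies in the last box.

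Any product $A$ of consecutive differentials of branches sends horizontal vectors to vectors of slope less than $1/2$. Hence its upper left entry dominates the upper right one and is comparable to $\|A\|$, and $A$ expands vectors of slope at most $1/2$ by a factor comparable to $\|A\|$. Let $A_1,A_2,\dots$ be the differentials along an orbit, and let $D_j$ be the modulus of the upper left entry of $A_j\cdots A_1$, with $D_0=1$. It follows that
\begin{equation}\label{e_prod}
D_{j+1}\ge3D_j,\qquad\|A_j\cdots A_{i+1}\|=O(D_j/D_i).
\end{equation}

\begin{lemm}\label{l_words}
Let $W$ be a word starting at $R$.
\begin{enumerate}[(i)]
\item $I_W$ is a segment in $[-0.6,0.6]$, which $p_W^x$ maps diffeomorphically onto $[-1,1]$. Appending a letter multiplies $|\partial_\alpha p_W^x|$ by a bounded factor, which is at least $2$, and at most $\Lambda$ for a loop.
\item If $W$ ends at $R$, let $\alpha_W$ be the zero of $p_W^x$. Then for $\alpha\in I_{W0^L}$,
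\[
A_W(\alpha)=A_W(\alpha_W)+O(2^{-L}\|A_W(\alpha_W)\|).
\]
\item Let $\alpha_*\in I_W$, $D:=\|A_W(\alpha_*)\|$ and $\alpha=\alpha_*+\kappa\alpha'$ with $|\alpha'|\le1$. Let $\Gamma(\alpha',u,v)$ have $C^\ell$-norm at most $\varepsilon$, where $|\kappa|\le\varepsilon$ and $\varepsilon D=o(1)$. Then, in $C^\ell$,
\[
T_W(p(\alpha_*)+\Gamma)=p_W(\alpha_*)+A_W(\alpha_*)\Gamma+O(\varepsilon^2D^2+|I||\kappa|D).
\]
\end{enumerate}
\end{lemm}
In (iii), $T_W$ is taken at the parameter $\alpha$, and the branches are extended, as iterates, to neighborhoods of their domains.
\begin{proof}
Appending a letter $T$ changes the velocity $p_W'$ into $DT\,p_W'+O(|I|)$. So the velocity stays horizontal, and (i) follows by induction from Lemma~\ref{l_G}(i).

The segment $I_{W0^L}$ contains $\alpha_W$. By (i), as $\alpha$ runs through it, the parameter and the $j$-th point of the orbit move by $O(2^{j-|W|-L})$, and so does $A_j$. Expanding the product and using~\eqref{e_prod}, we bound the relative change of $A_W$ by a multiple of $\prod_j(1+O(2^{j-|W|-L}))-1$. This proves (ii).

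For (iii), let $\Gamma_j$ be the displacement from the orbit of $p(\alpha_*)$ after $j$ letters. Then $\Gamma_j=A_j\Gamma_{j-1}+O(\|\Gamma_{j-1}\|_{C^\ell}^2+|I||\kappa|)$ in $C^\ell$. As long as $\|\Gamma_i\|_{C^\ell}=O(\varepsilon D_i)$ for $i<j$, we get from~\eqref{e_prod}
\[
\|\Gamma_j-A_j\cdots A_1\Gamma\|_{C^\ell}=O\Big(\sum_{i\le j}\frac{D_j}{D_i}(\varepsilon^2D_i^2+|I||\kappa|)\Big)=O(\varepsilon^2D_j^2+|I||\kappa|D_j).
\]
This is $o(\varepsilon D_j)$, which closes the induction.
\end{proof}

\subsection{Folds with prescribed critical values}
Let $t$ be the largest integer such that
\begin{equation}\label{e_t}
\Lambda^t|\epsilon_N|\le e^{-s^{90}}.
\end{equation}
Since $|\epsilon_N|\le e^{-N}$, we have $t\ge s^{99}$. Until \S\ref{ss_dim} we fix a word $W_0$ made of the entrance, any $t$ loops, and the exit. This is the free part of the itinerary. Let $a_0\in I$ be the parameter with coordinate $\alpha_{W_0}$. Write the first row of $A_{W_0}(\alpha_{W_0})$ as $\Pi_0\cdot(1,\zeta)$; then $|\zeta|<1$ and $|\Pi_0|=O(\Lambda^t)$. Define a function on $B_g$ by
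\[
\phi_g:=(\hat G_g^x+\zeta\hat G_g^y)(\alpha_{W_0},\cdot).
\]
We shall use it for the indices in $\cG:=\{N-ms^8:\ 1\le m\le s^{80}\}$. For these,
\begin{equation}\label{e_phi}
\phi_g=u^2-\tfrac14+o(1)\text{ in }C^2,\qquad\|\phi_g\|_{C^\ell}\le e^{O(s)},\qquad|d\phi_g|\ge e^{-s}.
\end{equation}
The first two estimates come from Lemma~\ref{l_G}. The third comes from (C3), because $\phi_g=K_g^{-1}\phi_{g-1}\circ F_g$ and $d\phi_{g-1}=(1,0)+o(1)$ on the image of $F_g$.

Let $(x_*,0)$ be the point of $B_N$ with coordinates $(u,v)=(\frac12,0)$. Note that $x_*$ and the $\phi_g$ are known before the coefficients in the next statement are chosen.

\begin{prop}\label{p_folds}
Let $(\beta_g)_{g\in\cG}$ be any real numbers with $e^{-s^2}\le|\beta_g|\le e^{s^2}$. There is a segment $I'\subset I$, with an affine coordinate $\alpha'\in[-1,1]$, such that:
\begin{enumerate}[(i)]
\item $I'$ is centered in $I_{W_0}$, lies within $2^{-L}$ of $a_0$, and $|I'|\asymp e^{-s}|\epsilon_N||I|$.
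\item For each $g\in\cG$ there is a map $\Theta_g\colon I'\times B_g\to\R^2$ such that, in the variables $(\alpha',u,v)$,
\[
\Theta_g=(\beta_g\phi_g,0)+O(\delta)\text{ in }C^2,\qquad\|\Theta_g\|_{C^\ell}\le(1+|\beta_g|)e^{O(s)}.
\]
Wherever its value lies in $U$, it coincides with a fixed iterate, and the corresponding orbit segment passes at distance $o(1)$ from the origin.
\item There are a box $B_0'$ and an iterate $F_0'$ that satisfy the conditions on $B_0$ and $F_0$ for a chain of size $s'$ over $I'$. The sides of $B_0'$ are $e^{O(s)}$, and its point $(\frac12,0)$ is $(x_*,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
We extend $W_0$ to a word whose expansion, at a suitable time, is $\beta_g/\epsilon_g$. Unless indicated otherwise, $\sigma$ and $\lambda$ are taken at $a_0$.

\emph{Step 1: multipliers of short words.} For a word $\su$ in the letters $0,1$, let $\chi(\su)$ be the derivative of $x\mapsto T^x_{\su}(x,0)$ at its unique zero, at the parameter $a_0$. Let $x_1$ be this zero for $\su=1$. For $\su=10^j1$, the second letter $1$ is entered at $(x_1,0)+O(\lambda^j)$, so the first one is entered at $x=x_1+\sigma^{-j}x_1/\chi(1)+O(\sigma^{-2j})$. Since $\lambda\sigma<1$, as $j\to\infty$,
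\[
\eta_j:=\log\frac{\chi(10^j1)}{\sigma^j\chi(1)^2}\sim c\,\sigma^{-j},\qquad c:=\frac{x_1\,\partial_x^2T_1^x(x_1,0)}{\chi(1)^2}\ne0 .
\]
Take a number with the sign of $c$ and modulus at most $\log\sigma$. For $j$ running from a large constant up to $j_1:=3s^3$, subtract $\eta_j$ from it as many times as possible without changing its sign. Each $\eta_j$ is used a bounded number of times, and the remainder is $O(\sigma^{-j_1})$. Adding copies of $\eta_{j_1}$, we can make the number of terms equal to an integer $O(s^3)$ fixed in advance, with total error $O(s^3\sigma^{-j_1})=O(\delta^2)$. Moreover $\chi(1)<0<\chi(0)$. Hence, for every $b\ne0$, there are $O(s^3)$ words $\su_i$ of length $O(s^3)$ with
\begin{equation}\label{e_dense}
\prod_i\chi(\su_i)\in b\,\sigma^{\Z}\,(1+O(\delta^2)).
\end{equation}

\emph{Step 2: multipliers of long words.} Consider a word $W=W_0\,0^{m_0}\su_1\,0^{m_1}\cdots\su_h\,0^{m_h}$, where all $m_i\ge L$, $|\su_i|=O(s^3)$ and $|W|\le N^2$. Put $\Pi(W):=\Pi_0\,\sigma^{\sum m_i}\prod\chi(\su_i)$. We claim that for $\alpha\in I_W$,
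\begin{equation}\label{e_matrix}
A_W(\alpha)=\Pi(W)\left[\begin{pmatrix}1&\zeta\\0&0\end{pmatrix}+O(\delta^2)\right].
\end{equation}
Indeed, $|a-a_0|\le2^{-L}$, and each $\su_i$ is entered with $|y|\le2^{-L}$ and left with $|x|\le2^{-L}$. The $C^2$-norm of $T_{\su_i}$ is at most $e^{O(s^3)}$, so the upper left entry of its differential is $\chi(\su_i)+O(2^{-L}e^{O(s^3)})$. Together with $L/2$ zeros on each side, it contributes the matrix $\sigma^L\chi(\su_i)(\diag(1,0)+O(2^{-L/2}))$. Multiplying these matrices and those of the remaining zeros, and applying Lemma~\ref{l_words}(ii) to $W_0$, gives~\eqref{e_matrix}.

\emph{Step 3: choice of the word.} We go through $\cG$ in increasing order and construct words $W_g$, each extending the previous one, with
\begin{equation}\label{e_tuned}
\Pi(W_g)\,\epsilon_g=\beta_g\,\sigma^{-L}(1+O(\delta^2)).
\end{equation}
When we reach $g$, the current value of $\Pi$ satisfies $|\Pi\epsilon_g|\le e^{-s^8}$. For the first index this follows from~\eqref{e_t} and $|\epsilon_g|\le e^{O(s^{89})}|\epsilon_N|$. For the others it follows from~\eqref{e_tuned} at the previous index and $|K_h|\le e^{-1}$. Append $0^{2L}\su_1\,0^{2L}\su_2\cdots$, where the $\su_i$ are given by~\eqref{e_dense} for $b=\beta_g/(\Pi\epsilon_g)$. This multiplies $\Pi$ by $e^{O(s^7)}$. Then append the number of zeros that gives~\eqref{e_tuned}; it is larger than $L$. All these words have length $O(sN)$, since $3^{|W_g|}\le|\Pi(W_g)|\le e^{sN}$. Let $W$ be the last one and $\alpha_*:=\alpha_W$.

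\emph{Step 4: proof of (i) and (iii).} Choose $m$ with $\sigma^m|\Pi(W)\epsilon_N|\asymp e^s$; then $L\le m\le N^2$. Let $\varpi$ be the first row of $DT_0^m\cdot A_W$ at $\alpha_*$, and put
\[
\kappa:=\frac2{\varpi\cdot p'(\alpha_*)},\qquad\varsigma:=\frac1{\varpi\cdot\partial_uG_N(\alpha_*,\frac12,0)}.
\]
By~\eqref{e_matrix} and Lemma~\ref{l_G}, $|\kappa|\asymp e^{-s}|\epsilon_N|$ and $|\varsigma|\asymp e^{-s}$. Define $I'$ by $\alpha=\alpha_*+\kappa\alpha'$, which gives (i). Define $B_0'\subset B_N$ by the parametrization $(u,v)\mapsto(\frac12+\varsigma(u-\frac12),\varsigma^2v)$. In these variables, Lemma~\ref{l_G} shows that $\Gamma:=G_N-p(\alpha_*)$ has $C^\ell$-norm at most $e^{O(s)}|\kappa|$, and that
\[
\Gamma=\kappa\alpha'\,p'(\alpha_*)+\varsigma(u-\tfrac12)\,\partial_uG_N(\alpha_*,\tfrac12,0)+O(e^{-s}|\kappa|)\quad\text{in }C^2.
\]
We have $|\kappa\Pi(W)|\asymp\sigma^{-m}$. By Lemma~\ref{l_words}(iii), the iterate $F_0':=T_0^m\circ T_W\circ G_N$ therefore has $C^\ell$-norm at most $e^{O(s)}$, and in $C^2$ it equals
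\[
(2\alpha'+u-\tfrac12,0)+O(e^{-s}+e^{O(s)}\sigma^{-m}+|I|).
\]
The error is $O(s^{-400})$, while a chain of size $s'$ allows an error of order $s^{-300}$. This proves (iii).

\emph{Step 5: proof of (ii).} Let $\Theta_g:=\diag(\sigma(a)^L,\lambda(a)^L)\circ T_{W_g}\circ G_g$. We have $|\kappa|\le e^{-s^8}|\epsilon_g|$. By Lemma~\ref{l_G}, $\Gamma:=G_g-p(\alpha_*)$ has $C^\ell$-norm at most $e^{O(s)}|\epsilon_g|$ in $(\alpha',u,v)$, and
\[
\Gamma=\epsilon_g\big(\hat G_g(\alpha_{W_0},\cdot)+O(\delta^2)\big)\quad\text{in }C^2 .
\]
By~\eqref{e_tuned}, the error term of Lemma~\ref{l_words}(iii) for $W_g$ is $O(\sigma^{-L}\delta^2)$. Also $p^x_{W_g}(\alpha_*)=O(\sigma^{-2L})$, because $W_g$ is either equal to $W$ or followed by $2L$ zeros. Now~\eqref{e_matrix} and~\eqref{e_tuned} give both estimates on $\Theta_g$. Where the value of $\Theta_g$ lies in $U$, the final linear map is the iterate $T_0^L$, and halfway through it the orbit is $O(2^{-L/2})$-close to the origin.
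\end{proof}

\subsection{Compositions of adjustable folds}
We now choose the $\beta_g$. All of them will be $e^{O(n)}$, and those that we do not use are set to $1$. We work in the \emph{model} in which $T_0,T_1,\sigma,\lambda$ are frozen at $a_0$ and $\Theta_g$ is replaced by $(\beta_g\phi_g,0)$. We call the latter map a \emph{fold}.

\begin{rema}\label{r_transfer}
Consider a composition of $O(n)$ maps $T_0,T_1$ and $O(\log s)$ folds in the model, on a set of points that enter each fold with $|u|,|v|\le0.9$ and leave it with $|x|\le3$. By Proposition~\ref{p_folds} and the chain rule, the corresponding true composition is an iterate for $a\in I'$. In the variables $(\alpha',x,y)$ its $C^\ell$-norm is at most $e^{O(n\log s)}$, and its $C^2$-distance to the model is at most $\delta e^{O(n\log s)}\le\sqrt\delta$.
\end{rema}

In this subsection folds act on the axis $y=0$, and $\phi_g$ is regarded as a function of $x$. By~\eqref{e_phi}, it has a critical point, at which $\phi_g=-\frac14+o(1)$ and $\phi_g''=e^{O(s)}$. It has zeros near $u=\pm\frac12$, at which $\phi_g'=e^{O(s)}$. On the segment $0.6\le u\le0.9$, which we call the \emph{inlet}, both $\phi_g$ and $\phi_g'$ are $e^{O(s)}$.

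A \emph{gate} is a list of $\ell+2$ distinct folds; its inlet is that of the first one. A function $\gamma$ on $[-1,1]$ is \emph{almost affine with slope $\tau$} if $(\gamma(w)-\gamma(0))/\tau=w+o(1)$ in $C^\ell$. Put
\[
H(w):=2^{-\ell}\big((1+w)^{2^\ell}-1\big),\qquad\text{so that }H(0)=0,\quad H'(0)=1 .
\]

\begin{lemm}\label{l_gate}
Let $\gamma$ be almost affine with slope $\tau$, with values in the inlet of a gate, and let $\gamma^*=y+\tau^*(H+o(1))$ in $C^\ell([-1,1])$. Assume that
\[
|y|\le3,\qquad\tau,\tau^*=e^{O(n)},\qquad|\tau|\le e^{-P/2},\qquad|\tau^*|\ge|\tau|^{20}.
\]
Then the coefficients of the gate can be chosen, of size $e^{O(n)}$, so that the composition $\Psi$ of its folds satisfies: $(\Psi\circ\gamma-y)/\tau^*$ is bounded in $C^\ell$, and $\Psi\circ\gamma$ has the same $(\ell-1)$-jet at $0$ as $\gamma^*$.
\end{lemm}
\begin{proof}
Number the folds $0,\dots,\ell+1$. Let $c_h$ be the critical point of $\phi_h$ for $1\le h\le\ell$, and let $c_{\ell+1}$ be a zero of $\phi_{\ell+1}$. Define scales by
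\[
\tau_1:=c_1\frac{\phi_0'}{\phi_0}(\gamma(0))\,\tau,\qquad\tau_{h+1}:=c_{h+1}\frac{\phi_h''}{2\phi_h}(c_h)\,\tau_h^2 .
\]
Thus $\tau_h=e^{O(s)}\tau^{2^{h-1}}$. Put $\beta_{\ell+1}:=2^{-\ell}\tau^*/(\tau_{\ell+1}\phi'_{\ell+1}(c_{\ell+1}))$. There is a point $\tilde c_{\ell+1}$ within $e^{O(s)}|\tau|$ of $c_{\ell+1}$ such that $\beta_{\ell+1}\phi_{\ell+1}(\tilde c_{\ell+1}+\tau_{\ell+1})=y$. Let $\tilde c_h:=c_h$ for $h\le\ell$. For $b=(b_1,\dots,b_\ell)$ in the unit ball, put
\[
\beta_0:=\frac{c_1+\tau_1}{\phi_0(\gamma(0))},\qquad\beta_h:=\frac{\tilde c_{h+1}+b_h\tau_{h+1}}{\phi_h(c_h)}\quad(1\le h\le\ell).
\]
Use the coordinate $x=\tilde c_h+\tau_hw$ in the $h$-th box, and recall that $|c_h|\ge1/s$. By Taylor's formula, the following holds in $C^\ell$ on bounded sets. The map $\beta_0\phi_0\circ\gamma$ is $1+w+o(1)$. The $h$-th fold is $w^2+b_h+o(1)$ for $1\le h\le\ell$. The last fold is $y+2^{-\ell}\tau^*(w-1+o(1))$. Hence, uniformly in $b$,
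\[
(\Psi\circ\gamma(w)-y)/\tau^*=2^{-\ell}(S_b(1+w)-1)+o(1),
\]
where $S_b$ is the composition of the maps $w\mapsto w^2+b_h$.

At $b=0$ the main term is $H$, and $\partial_{b_h}S_b(X)=2^{\ell-h}X^{2^\ell-2^h}$. These $\ell$ monomials have distinct degrees, so their $(\ell-1)$-jets at $X=1$ are independent, by Vandermonde's determinant. Thus the $(\ell-1)$-jet of the main term at $w=0$ is a local diffeomorphism of $b$. By degree theory, a continuous map that is $o(1)$-close to it covers a fixed neighborhood of the jet of $H$. This neighborhood contains the jet of $(\gamma^*-y)/\tau^*$.
\end{proof}

Next we prescribe jets at many points at once. Let $k=2^d$ be the least power of $2$ with $k\ge s^{76}$, and identify $\{1,\dots,k\}$ with $\{0,1\}^d$. A family of points $(x_i)$ is a \emph{tree} if, for some $\Delta\in\{\sigma^{-P},\lambda^P\}$,
\[
|x_i-x_{i'}|=\Delta^{m+1}e^{O(s)}\qquad(i\ne i'),
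\]
where $m$ is the length of the longest common prefix of $i$ and $i'$. We also allow the same condition with suffixes in place of prefixes. A \emph{switch} is a set of $2k-1$ gates, one for each binary word of length at most $d$; its inlet is that of the gate of the empty word. Different gates always use different folds.

We call a number \emph{moderate} if it is $e^{O(s^{1.3})}$, and we put
\[
\nu:=\sigma^{-n/15},\qquad\mu:=\lambda^n .
\]
Any fixed positive power of $\nu$ times a moderate number is $o(1)$. The choice of $\ell$ gives
\begin{equation}\label{e_ell}
\nu^{\ell-16}\le\mu\le\nu^{15}.
\end{equation}

\begin{lemm}\label{l_switch}
Let a switch be given, and let $\gamma_i,\gamma_i^*$, $1\le i\le k$, be functions on $[-1/\nu,1/\nu]$ such that:
\begin{itemize}
\item $(\gamma_i(0))$ is a tree lying within $e^{-P/2}$ of the center of the inlet;
\item $w\mapsto\gamma_i(w/\nu)$ is almost affine, and its slope is $e^{O(n)}$ and of modulus at most $\nu e^{O(s^{1.3})}$;
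\item $\gamma_i^*(w/\nu)=y_i+\tau_i^*(H(w)+o(1))$ in $C^\ell$, with $|y_i|\le3$ and $\nu^{15}\le|\tau_i^*|\le1/\nu$.
\end{itemize}
Then the coefficients can be chosen so that, for every $i$, a composition $\Psi_i$ of $d+1$ of the gates satisfies
\[
\Psi_i\circ\gamma_i=\gamma_i^*+O(|\tau_i^*|\nu^\ell)\quad\text{in }C^2([-2,2]).
\]
\end{lemm}
\begin{proof}
We treat prefixes; for suffixes, read the indices backwards. We first send each point $\gamma_i(0)$ to the inlet of the gate $i$.

Take a binary word of length less than $d$. Suppose that the points whose index begins with it have been brought within $e^{-P/3}$ of the part $0.7\le u\le0.8$ of the inlet of its gate. Suppose also that their diameter is $\Delta e^{O(s)}$, and that the ratios of their mutual distances have changed by a factor at most $2$. They form two groups, according to the next digit. Pick points $x_0$ and $x_1=x_0+\Delta^{1/2}w_1$, one in each group, so that $w_1=\Delta^{1/2}e^{O(s)}$. Pick targets $\bar x_0,\bar x_1$ in the parts $0.7\le u\le0.8$ of the inlets of the two next gates, with $\bar x_1-\bar x_0=e^{O(s)}$. Apply Lemma~\ref{l_gate} with
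\[
\gamma(w)=x_0+\Delta^{1/2}w,\qquad\gamma^*=\bar x_0+\frac{\bar x_1-\bar x_0}{w_1}H .
\]
On the convex hull of our points, the derivative of the gate is $\frac{\bar x_1-\bar x_0}{x_1-x_0}$ up to a relative error at most $\Delta^{1/2}e^{O(s)}$. So each group lands within $e^{-P/3}$ of its target, and has diameter $\Delta e^{O(s)}$ unless it is a single point. The constant in this $O(s)$ does not grow from step to step, since it depends only on ratios of distances in the original tree. The distortion accumulated over $d$ steps is $1+o(1)$. The induction therefore continues.

Let $\mathcal R_i$ be the composition of the $d$ gates met by $\gamma_i(0)$. It is defined on a neighborhood of moderate size, where its derivative is moderate and its $C^\ell$-norm is at most moderate. Hence $\mathcal R_i\circ\gamma_i(w/\nu)$ is almost affine, with slope of modulus at most $\nu e^{O(s^{1.3})}$. Apply Lemma~\ref{l_gate} to this function and to $\gamma_i^*(w/\nu)$, using the gate $i$. The resulting difference vanishes to order $\ell$ at $w=0$ and has $C^\ell$-norm $O(|\tau_i^*|)$. Substituting $w=\nu z$ gives the estimate.
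\end{proof}

\subsection{A longer chain}
The new chain passes $k^2$ times near the critical points of a single fold, each time at a different height. This height records two indices $i$ and $j$, and the fold turns it into a horizontal position. Switches then read $j$ and $i$ in turn, and send the orbit to the next critical point.

\begin{lemm}\label{l_chain}
The coefficients of $O(k)$ folds can be chosen so that $B_0'$ and $F_0'$ extend to a chain of size $s'$ over $I'$.
\end{lemm}

\begin{proof}
We use five switches, called $1,2,3,3',4$, and one more fold $\beta\phi$. The coefficient $\beta$ is chosen so that the critical point $c$ of $\phi(\cdot,0)$ is sent to the center of the inlet of switch~$1$.

\emph{Step 1: three trees.} For $i=(i_1,\dots,i_d)$ let $\sw_i:=1\,0^Pi_1\,0^P\cdots i_d\,0^P$. The map $T_{\sw_i}$ sends a segment of the axis $y=0$ onto a graph over $[-1,1]$:
\[
T_{\sw_i}(\iota_i(x),0)=(x,\xi_i(x)).
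\]
Here $\iota_i'$ is moderate, and $\iota_i$, $T_{\sw_i}$, $T_{\sw_i}^{-1}$ have at most moderate $C^\ell$-norms. Moreover $\|\xi_i\|_{C^\ell}=O(\lambda^P)$, because each run $0^P$ flattens the graph. Put $h_i:=\xi_i(0)$.

Suppose that the longest common suffix of $i\neq i'$ has length $m$. Just after the last letter at which the two words differ, one graph is $O(\lambda^P)$-close to the axis and the other lies in the image of $T_1$. Their vertical distance is then $\asymp1$ everywhere. Afterwards each letter $0$ multiplies vertical distances by $\lambda$, and each letter $1$ by a factor $\asymp1$. Therefore
\begin{equation}\label{e_heights}
|\xi_i-\xi_{i'}|=\lambda^{(m+1)P}e^{O(d)}\quad\text{on }[-1,1].
\end{equation}
In particular $(h_i)$ is a tree.

By~\eqref{e_phi}, both $\partial_x^2\phi$ and $\partial_y\phi$ are $e^{O(s)}$ on a neighborhood of $(c,0)$ of size $e^{O(s)}$. So $x\mapsto\phi(x,\xi_j(x))$ has a nondegenerate critical point $c_j$ within $\lambda^Pe^{O(s)}$ of $c$. Put
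\[
X_j:=\iota_j(c_j),\qquad\Phi_j:=\beta\phi\circ T_{\sw_j}.
\]
Suppose that the longest common prefix of $j\ne j'$ has length $m$. At the first letter where the two words differ, the orbits of $X_j$ and $X_{j'}$ lie on the same horizontal graph, one in the domain of $T_1$ and the other in $|x|\le\sigma^{-P}$. Pulling back gives $|X_j-X_{j'}|=\sigma^{-(m+1)P}e^{O(d)}$. So $(X_j)$ is a tree.

At $(X_j,0)$ we have $\partial_x\Phi_j=0$, while $\partial_x^2\Phi_j$ is moderate. So is $\partial_y\Phi_j$, because $|d\Phi_j|$ is. Let $x=\zeta_j(y)$ be the curve through this point on which $\partial_x\Phi_j=0$, and put $m_j:=\zeta_j'(0)$ and $V_j(y):=\Phi_j(\zeta_j(y),y)$. Since $V_j'(y)=\partial_y\Phi_j(\zeta_j(y),y)$, the function $V_j$ is $C^\ell$ with moderate derivative. On a neighborhood of moderate size, Taylor's formula gives
\begin{equation}\label{e_fold}
\Phi_j(x,y)=V_j\big(y+Q_j(x,y)(x-\zeta_j(y))^2\big).
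\end{equation}
The number $q_j:=Q_j(X_j,0)$ is moderate, and $\|V_j\|_{C^\ell}$, $\|\zeta_j\|_{C^2}$, $\|Q_j\|_{C^2}$ are at most moderate. Finally, $V_j(0)$ is the extreme value of $\beta\phi$ on the graph of $\xi_j$ near $c$. By~\eqref{e_heights} and the bounds on $\partial_y\phi$, the family $(V_j(0))$ is a tree. It lies within $\lambda^Pe^{O(s)}$ of the center of the inlet of switch~$1$.

\emph{Step 2: the boxes.} Put
\[
X_{ij}:=X_j+\mu m_jh_i,\qquad\varrho:=\mu\nu^7,\qquad z_{ij}:=\xi_i(\nu^{15}X_j).
\]
Let $B_{ij}$ be the box with center $\iota_i(\nu^{15}X_{ij})$, $\rho=\nu^{15}\varrho\,\iota_i'(\nu^{15}X_{ij})$ and $\rho'=e^{-s^{1.45}}$. It lies in the domain of $T_1$ and meets the requirements on the boxes of a chain of size $s'$. On the axis we use the parametrization
\[
x=\iota_i(\nu^{15}X),\qquad X=X_{ij}+\varrho u .
\]
This $u$ differs from the affine coordinate of $B_{ij}$ by $O(\nu^{14})$ in $C^2$, which will be negligible.

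The map $T_0^n\circ T_{\sw_i}$ sends the point $(x,0)$ to $(X,y)$, where $y=\mu\xi_i(\nu^{15}X)$. In $C^2$ as functions of $u$, both $\zeta_j(y)-X_{ij}$ and $y/\mu-z_{ij}$ are bounded by $\mu\nu^{15}$ times a moderate number; here we used $\mu\le\nu^{15}$. By~\eqref{e_fold},
\begin{equation}\label{e_Z}
\Phi_j(X,y)=V_j(\mu Z(u)),\qquad Z(u)=z_{ij}+q_j\,\mu\nu^{14}\big(u^2+O(\nu^{1/2})\big)\ \text{ in }C^2.
\end{equation}

\emph{Step 3: the switches.} Define the successor $(i',j')$ of $(i,j)$ to be $(i+1,j)$ if $i<k$, and $(1,j+1)$ if $i=k$ and $j<k$. Let $\hat H(z):=H(\nu z)/\nu$, which is $O(\nu)$-close to the identity in $C^\ell([-3,3])$, and put
\[
Y_j(z):=C_4+\hat H(z)+\nu^2\hat H^{-1}(X_j+\mu m_jz).
\]
We apply Lemma~\ref{l_switch} with the following data.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|l|l}
\text{switch}&\text{index}&\gamma(z)&\gamma^*(z)\\\hline
1&j&V_j(\mu z)&C_2+\hat H(z)+\nu^2X_j\\\hline
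2&i<k&C_2+\hat H(\xi_i(\nu^{15}z))+\nu^2z&C_3+\hat H(z)+\nu^2h_{i+1}\\
 &i=k&C_2+\hat H(\xi_k(\nu^{15}z))+\nu^2z&C_{3'}+\hat H(z)+\nu^2h_1\\\hline
3&j&C_3+\hat H(X_j)+\nu^2z&Y_j(z)\\\hline
3'&j<k&C_{3'}+\hat H(X_j)+\nu^2z&Y_{j+1}(z)\\
 &j=k&C_{3'}+\hat H(X_k)+\nu^2z&x_*+\hat H(z)-\hat H(h_1)\\\hline
4&i&C_4+\hat H(h_i)+\nu^2z&\iota_i\big(\nu^{15}(\hat H(z)+\varrho/2)\big)
\end{array}
\]
By Step 1, the points $\gamma(0)$ of each switch form a tree. The constants $C_2,C_3,C_{3'},C_4$ are chosen to put one point of this tree at the center of the inlet. The slope of $\gamma(w/\nu)$ is $\mu V_j'(0)/\nu$ for switch~$1$ and $\nu$ for the others. We have $\tau^*=\nu^{14}\iota_i'(0)$ for switch~$4$ and $\tau^*=1/\nu$ for the others. So the hypotheses of the lemma hold.

Let $(i,j)\ne(k,k)$ and $|z_1-z_{ij}|\le\nu^7$. Send the point $V_j(\mu z_1)$ through switch~$1$ with index $j$, switch~$2$ with index $i$, switch~$3$ (or $3'$ if $i=k$) with index $j$, and switch~$4$ with index $i'$. Write the points at which it enters the last three switches as $\gamma(z_2),\gamma(z_3),\gamma(z_4)$, using the corresponding rows of the table. Up to errors $O(\nu^{\ell-1})$ in $C^2$ on the right hand sides,
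\begin{align*}
\hat H(\xi_i(\nu^{15}z_2))+\nu^2z_2&=\hat H(z_1)+\nu^2X_j,\\
\hat H(X_j)+\nu^2z_3&=\hat H(z_2)+\nu^2h_{i'},\\
\hat H(h_{i'})+\nu^2z_4&=\hat H(z_3)+\nu^2\hat H^{-1}(X_{j'}+\mu m_{j'}z_3).
\end{align*}
Each of the three maps $z_h\mapsto z_{h+1}$ has derivative $\nu^{-2}(1+o(1))$ and second derivative $O(\nu^{-4})$. At $z_1=z_{ij}$ we find successively
\[
z_2=X_j+O(\nu^{\ell-3}),\qquad z_3=h_{i'}+O(\nu^{\ell-5}),\qquad\hat H(z_4)=X_{i'j'}+O(\nu^{\ell-7}).
\]
In particular all the $z_h$ stay in $[-2,2]$. The point leaves switch~$4$ at $\iota_{i'}(\nu^{15}\Xi(z_1))$, where, by~\eqref{e_ell},
\[
\Xi(z_{ij})=X_{i'j'}+\varrho/2+O(\mu\nu^9),\qquad\Xi'=\nu^{-6}(1+o(1)),\qquad\Xi''=O(\nu^{-12}).
\]
Substituting $z_1=Z(u)$ from~\eqref{e_Z}, we obtain the map from the axis of $B_{ij}$ to $B_{i'j'}$:
\begin{equation}\label{e_link}
\frac{\Xi(Z(u))-X_{i'j'}}{\varrho}=\frac12+K\big(u^2+O(\nu^{1/2})\big)\ \text{ in }C^2,\qquad K=q_j\nu(1+o(1)).
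\end{equation}

For $(i,j)=(k,k)$ we stop after switch~$3'$. As a function of $z_1$, its output has value $x_*+O(\mu\nu^{11})$ at $z_{kk}$, derivative $\nu^{-4}(1+o(1))$ and second derivative $O(\nu^{-8})$. So the map from the axis of $B_{kk}$ to $B_0'$ also has the form~\eqref{e_link}, now with $K$ equal to $\mu\nu^{10}$ times a moderate number.

\emph{Step 4: back to the family.} In both cases $e^{-O(n)}\le|K|\le\nu^{1/2}$. Since $\rho'=e^{-s^{1.45}}$, each model map is defined on the whole box. In box coordinates its dependence on $v$ is at most $e^{O(n\log s)}\rho'$ in $C^2$. By Remark~\ref{r_transfer}, the true iterate differs from the model by at most $\sqrt\delta\,e^{O(s^{1.45})}$ in $C^2$, and has $C^\ell$-norm at most $e^{O(s^{1.45})}$. This gives (C1) and (C2) with $s'$ in place of $s$.

The first component of the model is the composition of a local diffeomorphism whose inverse has differential at most $e^{O(n)}$, of the function $\beta\phi$, and of a map of the line with derivative $e^{O(n)}$. By~\eqref{e_phi}, its differential is at least $e^{-O(s^{1.45})}$ in box coordinates. The second component of the model is zero. This gives (C3). Finally $k^2\ge s^{152}$, so the last $\lceil s'^{100}\rceil$ boxes, followed by $B_0'$, form the required chain.
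\end{proof}

\subsection{Sinks and thick horseshoes}
Lemma~\ref{l_chain} uses $O(s^{76})$ of the $s^{80}$ available folds. We need two more.

\begin{lemm}\label{l_sink}
Let $m\ge5$. The coefficients of two folds can be chosen so that, for every $a\in I'$:
\begin{enumerate}[(i)]
\item $f_a$ has a sink whose orbit passes at distance $o(1)$ from the origin;
\item if $s$ is large enough in terms of $m$, the family has a horseshoe of type $(2^{m-2},2^{m+2})$ over a neighborhood of $a$.
\end{enumerate}
\end{lemm}
\begin{proof}
Take a fold with critical point $c$. For $b\in[-3,0]$ put $\tau:=2\phi(c)/(c\phi''(c))$ and $\beta:=(c+b\tau)/\phi(c)$. Note that $|\tau|=O(s\rho^2)=o(|\rho|)$. Use the coordinates $x=c+\tau w$ and $y=e^{-s^{1.45}}v$. On the axis the fold becomes a map $\psi$ with $\psi(0)=b$, $\psi'(0)=0$ and $\psi''=2+o(1)$ throughout its box. The true iterate is $(w^2+b,0)+o(1)$ in $C^1$ on bounded sets. The choice $b=0$ gives an attracting fixed point, and (i) follows from Proposition~\ref{p_folds}(ii).

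For (ii) take another fold, and let $B_*:=\{|w|,|v|\le1\}$. In the variable $w=2\cos\vartheta$, the map $w^2-2$ doubles $\vartheta$. Hence $(-1,1)$ contains $2^{m-2}$ disjoint segments that its $m$-th iterate maps onto $[-\sqrt2,\sqrt2]$, with derivative of modulus in $(2^{m-1},2^{m+1})$. Fix $b<-2$ close enough to $-2$. For $s$ large these segments give the loops. A high power of $T_0$ gives the entrance.

It remains to find the exit; constants may now depend on $b$. Let $w_b$ be the positive fixed point of $w^2+b$. As $b<-2$, we have $w_b<b^2+b$. The map $\psi^2$ is monotone on $[0,1]$, with $\psi^2(0)=b^2+b+o(1)$ and $\psi^2(1)<0$. Let $w_0>0$ be a zero of $\phi$, and let $w_{h+1}$ be the positive preimage of $w_h$ under $\psi$. Since $w_0=e^{O(s)}$, some $w_h$ with $h=O(\log s)$ is smaller than $(w_b+b^2+b)/2$. Then $w_h=\psi^2(\bar w)$, where $\bar w$ lies in a compact subset of $(0,1)$ depending only on $b$.

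Thus $h+3$ applications of the fold send $\bar w$ to the origin $x=0$. The derivative there is $e^{O(s\log s)}$, and the $C^2$-norm nearby is at most of this order. Followed by $T_0^n$, this composition maps a small segment around $\bar w$ onto $[-2,2]$ with large derivative. By Remark~\ref{r_transfer}, it defines a branch from $B_*$ to $R$ at the parameter $a$. The conditions defining a horseshoe are open in $a$.
\end{proof}

\subsection{The Hausdorff dimension of $\cN$}\label{ss_dim}
We now let the $t$ loops of $W_0$ vary, and collect what has been proved.

\begin{prop}\label{p_step}
Let a prepared family have a horseshoe of type $(q,\Lambda)$. There is $c>0$ such that, for every chain of large enough size $s$ over a segment $I$, there are an integer $t\ge s^{99}$ and segments $I_{\mathbf i}\subset I$, $\mathbf i\in\{1,\dots,q\}^t$, with the following properties:
\begin{itemize}
\item there is a chain of size $s^{3/2}$ over $I_{\mathbf i}$;
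\item the conclusions of Lemma~\ref{l_sink} hold on $I_{\mathbf i}$, for any $m$ chosen beforehand;
\item $|I_{\mathbf i}|\ge\Lambda^{-t}e^{-2s^{90}}|I|$;
\item if $\mathbf i$ and $\mathbf i'$ first differ at position $j$, then $\operatorname{dist}(I_{\mathbf i},I_{\mathbf i'})\ge c\Lambda^{-j}|I|$.
\end{itemize}
\end{prop}
\begin{proof}
Let $I_{\mathbf i}$ be the segment $I'$ of Proposition~\ref{p_folds} for the loops $\mathbf i$ and the coefficients of Lemmas~\ref{l_chain} and~\ref{l_sink}. By~\eqref{e_t}, $|I_{\mathbf i}|\asymp\Lambda^{-t}e^{-s-s^{90}}|I|$. For the last item, let $W$ consist of the entrance and the $j-1$ common loops. At the centers of the two segments, $p_W$ lies in the domains of different loops. Its speed on $I_W$ is $O(\Lambda^j)$ by Lemma~\ref{l_words}(i). So the distance between the centers is at least a constant times $\Lambda^{-j}|I|$, which is much larger than the lengths of the segments.
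\end{proof}

Iterate this proposition, starting from a chain of large size $s_1$ over $I$, and put $s_{h+1}:=s_h^{3/2}$. A sequence $\mathbf i\in\{1,\dots,q\}^{\mathbb N}$, read in successive blocks, determines nested segments that shrink to a parameter $a(\mathbf i)$. At this parameter there are sinks whose orbits come arbitrarily close to the saddle at the origin. There must be infinitely many of them, so $a(\mathbf i)\in\cN$.

Suppose that $q\ge2$, and that $\mathbf i$ and $\mathbf i'$ first differ at a position $j$ which is read at step $h$. Then $j\ge s_{h-1}^{99}$ if $h>1$, and
\[
|a(\mathbf i)-a(\mathbf i')|\ge c\,|I|\,\Lambda^{-j}\exp\Big(-2\sum_{h'<h}s_{h'}^{90}\Big)\ge c\,|I|\,\Lambda^{-j}e^{-O(j^{10/11})}.
\]
Give the space of sequences the metric $q^{-j}$, for which it has dimension $1$. The map $a(\mathbf i)\mapsto\mathbf i$ is H\"older with every exponent less than $\log q/\log\Lambda$. Hence
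\begin{equation}\label{e_dim}
\HD(\cN\cap I)\ge\frac{\log q}{\log\Lambda}.
\end{equation}

Let $s_0$ be the threshold of Proposition~\ref{p_step} for the trivial horseshoe. It depends only on $\theta$, $T_0$ and $T_1$, and is locally uniform. Take a chain of size at least $s_0$ over $I$, and fix $m\ge5$. Iterating with the trivial horseshoe gives chains of arbitrarily large size, over segments of $I$ that shrink to a parameter $a_\infty$. By Lemma~\ref{l_sink}(ii), there is a horseshoe of type $(2^{m-2},2^{m+2})$ over a compact neighborhood of $a_\infty$. Fix this horseshoe. Far enough along the sequence, the segments lie in this neighborhood and their chains are large enough for~\eqref{e_dim} to apply. Thus $\HD(\cN\cap I)\ge(m-2)/(m+2)$. Letting $m\to\infty$ proves Proposition~\ref{p_main}.\qed

\section{Conclusions}\label{s_concl}
For generic smooth unfoldings, the Newhouse set is as large as Hausdorff dimension allows. In particular, one cannot prove that it has measure zero by bounding its dimension. Our construction prescribes infinitely many long pieces of itinerary, and it does not decide whether $\cN$ has positive Lebesgue measure.

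We do not prove the result for \emph{every} nondegenerate unfolding, for instance for the H\'enon family with a given Jacobian. Genericity is used only to linearize the saddle and to obtain $T_1$ and the first chain. Proposition~\ref{p_main} is a criterion that involves finitely many iterates, but we do not know how to check it in a given family.

We also do not know whether $r_0$ can be taken independent of $\theta$. Apart from the linearization, this dependence comes from~\eqref{e_ell}: the Taylor remainders must be smaller than the vertical contraction $\lambda^n$.

\appendix
\section{Proof of Theorem~\ref{t_seed}}\label{s_seed}
\subsection{Two known results}
The first is due to Gonchenko, Turaev and Shilnikov~\cite{GTS01,GTS07}; see also~\cite[Theorem~1]{MT26}.

\begin{theo}\label{t_GTS}
Let a $C^\infty$ surface diffeomorphism have a saddle periodic orbit with a homoclinic tangency. Then it is a $C^\infty$-limit of diffeomorphisms for which the continuation of this orbit has homoclinic tangencies of every finite order.
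\end{theo}

The second is Sternberg's theorem with a parameter~\cite{St58,Ta71}. We recall its proof, because we need the change of coordinates to be close to the identity.

\begin{lemm}\label{l_lin}
For all $\theta>1$ and $l\ge1$ there is an integer $r(l,\theta)\ge l$ with the following property. Let $r=r(l,\theta)$ and let $\mathcal L_a=\diag(\sigma(a),\lambda(a))$ be of class $C^r$ in $a$. Assume that $\sigma>3$, that $\sigma^{-\theta}<\lambda<\sigma^{-1}$, and that $\log\lambda(0)/\log\sigma(0)$ is irrational. Let $Y$ be a compact rectangle centered at the origin and $J$ a small enough segment around $0$. Then every family $C^r$-close to $\mathcal L$ near $J\times Y$ is conjugate on $Y$ to a family of diagonal linear maps, by changes of coordinates that are $C^l$-close to the identity in $(a,x,y)$.
\end{lemm}
\begin{proof}
Let $K$ be a large integer depending on $l$ and $\theta$. If $J$ is small, there is no resonance of order at most $2K+1$ over $J$. Move the saddle to the origin, straighten its invariant manifolds, and remove the nonlinear terms of degree at most $2K+1$ by polynomial changes of coordinates. These changes are close to the identity, and they cost a number of derivatives that depends only on $K$. By Taylor's formula the map becomes
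\[
F=\big(x(\tilde\sigma+x^KA_1+y^KA_2),\ y(\tilde\lambda+x^KA_3+y^KA_4)\big),
\]
with $C^{l+1}$-small functions $A_i$. Cut these functions off outside a neighborhood of $Y$. Let $F_1$ be the map obtained by deleting $A_2$ and $A_4$, and let $\tilde{\mathcal L}$ be the linear part.

On bounded sets, the $y$-coordinate of $F^m$ and the $x$-coordinate of $F_1^{-m}$ are $O(\sigma^{-m/2})$. The derivatives of order at most $l+1$ of the iterates involved are $O(\sigma^{Cm})$, where $C$ depends only on $l$ and $\theta$. Since $F-F_1$ is divisible by $y^K$ and $F_1-\tilde{\mathcal L}$ by $x^K$, for $K$ large the successive differences of the sequences $F_1^{-m}\circ F^m$ and $\tilde{\mathcal L}^m\circ F_1^{-m}$ are bounded in $C^l$ by a small multiple of $2^{-m}$. Their limits are close to the identity, and conjugate $F$ to $F_1$ and $F_1$ to $\tilde{\mathcal L}$.
\end{proof}

We set $r_0(\theta):=r(\ell,\theta)$.

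\subsection{Construction of the first chain}
Fix a finite $r\ge r_0(\theta)$ and a family in $\mathcal U^r_\theta(\mathcal J)$. We shall approximate it in $C^r$ by a family that has a whole $C^{r_0}$-neighborhood satisfying the conclusion of Theorem~\ref{t_seed}. This also covers the $C^\infty$ case, since $r$ is arbitrary and smooth families are dense.

\emph{Step 1: an arc of tangency.} We may assume that the family is $C^\infty$ and has a tangency at $a=0\in\mathcal J$. A perturbation of $f_0$ extends to the family by composition with a fixed diffeomorphism. By Theorem~\ref{t_GTS} we may assume that the tangency has order greater than $r$. A smooth $C^r$-small perturbation then makes the stable and unstable manifolds share an arc. A further perturbation near the saddle, preserving its local invariant manifolds, makes $\log|\lambda|/\log|\sigma|$ irrational at $a=0$.

Let $T_0$ be an iterate that fixes the saddle, with positive multipliers and $\sigma>3$. After an affine change of coordinates that magnifies a small neighborhood of the saddle, it is close to its linear part. Lemma~\ref{l_lin} with $l=r$ gives $C^r$ charts, defined near $\overline U$, in which $T_0$ is linear. Up to changing the signs of the coordinates, there are a segment $\Sigma\subset(0,1)$ and an iterate $\mathcal F$ that sends $\Sigma\times\{0\}$ into $\{0\}\times(0,1)$ at $a=0$. On this arc $\partial_y\mathcal F^x\ne0$.

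If the chart and $\Sigma$ are small, the transition $\mathcal F$ passes exactly once through some disc that is not visited by the orbit segments defining $T_0$. By perturbing the family in this disc, we can add to $\mathcal F^x$, near $\Sigma\times\{0\}$, any $C^r$-small function of $(a,x)$ supported over the interior of $\Sigma$. This does not change $T_0$. Split $\Sigma$ into two segments $\Sigma_1$ and $\Sigma_2$. A first such perturbation, vanishing at $a=0$, gives $\omega:=\partial_a\mathcal F^x(z_0,0)|_{a=0}\ne0$ at an interior point $z_0$ of $\Sigma_2$. From now on $\sigma$ and $\lambda$ are taken at $a=0$.

\emph{Step 2: the branch $T_1$.} Let $\psi_1$ be a smooth function supported in the interior of $\Sigma_1$ that maps a segment $\Sigma_1'$ onto $[-2,2]$, with $\psi_1'<0$ and $\psi_1''\ne0$ on $\Sigma_1'$. For $m$ large, add $\sigma^{-m}\psi_1$ to $\mathcal F^x$, and let $T_1:=T_0^m\circ\mathcal F\circ T_0^m$ on $\sigma^{-m}\Sigma_1'\times[-1,1]$. At $a=0$, in the variables $X=\sigma^mx$ and $y$,
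\[
T_1=(\psi_1(X),0)+O((\lambda\sigma)^m)\ \text{ in }C^2,\qquad T_1^y=\lambda^m\mathcal F^y\ne0 .
\]
So the family is prepared over a small segment $J$ around $0$. The next perturbation changes neither $T_0$ nor $T_1$, so the threshold $s_0$ is now fixed.

\emph{Step 3: the chain.} Take $s\ge s_0$ very large and $N=\lceil s^{100}\rceil$. Put $\rho:=N^{-3}$, redefine $m:=\lceil\sqrt s\,\rceil$, and choose $m'$ with $\sigma^{m'}\asymp\rho^{-3}$. Complete $z_0$ to points $z_0,\dots,z_N$ that are equally spaced in a fixed segment interior to $\Sigma_2$. Choose a smooth function $\psi_2$ supported in the interior of $\Sigma_2$, with $C^r$-norm at most $N^{O(1)}$, such that on $|x-z_g|\le\rho$
\[
\psi_2(x)=\sigma^{-m'}\Big(\frac{x-z_0}\rho-\frac12\Big)\quad(g=0),\qquad\psi_2(x)=z_{g-1}+\frac\rho2+(x-z_g)^2\quad(g\ge1).
\]
Add $\sigma^{-m}\psi_2$ to $\mathcal F^x$. This perturbation tends to $0$ in $C^r$ as $s\to\infty$.

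Let $B_g$ be the box with center $z_g$, with this $\rho$, and with $\rho':=\sigma^{-m}\rho^4$. Parametrize $I$ by $a=2\alpha\,\sigma^{-m-m'}/\omega$. Put
\[
F_0:=T_0^{m+m'}\circ\mathcal F|B_0,\qquad F_g:=T_0^m\circ\mathcal F|B_g\quad(g\ge1).
\]
The following estimates hold in $C^\ell$ in the variables $(\alpha,u,v)$. The function $\sigma^m\mathcal F^x-\psi_2$ vanishes when $a=y=0$. It is $O(\rho^3)$ on every $B_g$, and equals $\sigma^{-m'}(2\alpha+O(\rho))$ on $B_0$. Hence, in box coordinates,
\[
F_0^x=2\alpha+u-\tfrac12+O(\rho),\qquad F_g^x=\tfrac12+\rho\,(u^2+O(\rho))\quad(g\ge1).
\]
All the second components are $O((\lambda\sigma)^m\rho^{-4})$, which is smaller than any power of $1/N$. Moreover $|\partial_vF_g^x|\asymp\rho^3$ for $g\ge1$. So we have a chain of size $s$ with $K_g=\rho$, and all the inequalities of Definition~\ref{d_chain} are strict.

By Lemma~\ref{l_lin}, every $C^{r_0}$-close family has linearizing charts that are $C^\ell$-close to ours. In these charts it is prepared, it admits the same threshold $s_0$, and the same boxes and iterates form a chain of size $s$.\qed

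\end{document}
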